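\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\par\medskip\noindent{\bf Proof of #1: \ }}{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathsf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\acc}{acc}

\title{The Sparse Strikes Back: The Streaming Complexity of\\ Near-Exact Matching Size Estimation in Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum matching size of a sparse (bounded arboricity) graph can be estimated within a constant factor by a streaming algorithm of polylogarithmic space. We ask how much space a factor of $1+\eps$ takes when the edges arrive in adversarial order. For every fixed arboricity $c\ge2$, the answer is $n^{1-\exp(-\eps^{-\Theta(1)})}$.
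\begin{itemize}
\item {\em (Lower Bound)} On insert-only streams of graphs with maximum degree $3$, every algorithm needs $n^{1-\exp(-\Omega(\eps^{-1/4}))}$ space, even with $\Omega(\eps^{-1/4})$ passes. The previous bound for $p$ passes was $n^{1-O(\eps p)}$, so the dependence on $\eps$ improves exponentially.
\item {\em (Algorithms)} One pass and $n^{1-(\eps/c)^{O(1/\eps)}}$ space suffice, even with deletions. For planar graphs, and any class that excludes a fixed minor, $n^{1-\poly(\eps)}$ space suffices, which is optimal up to the polynomial.
\end{itemize}
The lower bound comes from two graphs of degree $3$ whose matching sizes differ by $\eps n$, although they contain the same number of copies of every graph with up to $\exp(\Omega(\eps^{-1/4}))$ edges.
\end{abstract}

\section{Introduction}

A streaming algorithm with $o(n)$ space has no room for a large matching of an $n$-vertex graph, but it may still be able to estimate the size $M^*$ of a maximum matching. In adversarial order, the main positive results concern graphs of bounded {\em arboricity}. A graph has arboricity at most $c$ if it is a union of $c$ forests. Planar graphs have arboricity at most $3$, and every class that excludes a fixed minor has bounded arboricity.

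Esfandiari et al.~\cite{EHLMO15} obtained an $O(c)$-approximation in $\tilde O(cn^{2/3})$ space. Cormode, Jowhari, Monemizadeh and Muthukrishnan~\cite{CJMM17} reduced the space to polylogarithmic by counting the {\em $\alpha$-good} edges, those followed in the stream by at most $\alpha$ edges at each endpoint. McGregor and Vorotnikova~\cite{MV18} sharpened the factor to $(c+2)(1+\eps)$.

Much less is known about accurate estimates. Bury and Schwiegelshohn~\cite{BS15} proved that a $(1+\eps)$-approximation needs $n^{1-O(\eps)}$ space in one pass. Following~\cite{AKSY20}, Assadi and N~\cite{AN21} extended this to $n^{1-O(\eps p)}$ for $p$ passes, on planar graphs. Bounds of this form are tight for testing connectivity in one pass~\cite{HP16}, and for the cycle counting problem from which they are derived~\cite{AN21}. This raises two questions. Can the matching size of a sparse graph be estimated to any fixed accuracy in $n^{1-\Omega(1)}$ space? If so, is the saving in the exponent polynomial in $\eps$?

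\subsection{Our Contributions}

The answer to the first question is yes. Our main result is that the answer to the second is no.

\begin{theorem}\label{thm:lower}
There is a constant $\gamma>0$ such that the following holds for every sufficiently small $\eps>0$ and all $n\ge n_0(\eps)$. Suppose a randomized algorithm makes at most $\gamma\eps^{-1/4}$ passes over an insert-only stream and, on every $n$-vertex graph of maximum degree $3$, outputs a $(1+\eps)$-approximation of $M^*$ with probability at least $2/3$. Then it uses more than $n^{1-\delta}$ bits, where $\delta=2^{-\gamma\eps^{-1/4}}$.
\end{theorem}

Graphs of maximum degree $3$ have arboricity at most $2$. A polynomial limit on the number of passes is unavoidable: in $\poly(1/\eps)$ passes, one can collect the neighborhoods of a few random edges and run a distributed approximation scheme~\cite{Har19} on them.

The next theorem shows that a single pass attains a bound of the same form as Theorem~\ref{thm:lower}.

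\begin{theorem}\label{thm:upper}
Fix $c\ge1$ and $0<\eps\le1/2$. Let $G$ be a graph of arboricity at most $c$, given by a stream of edge insertions and deletions. There is a one-pass algorithm that uses $\tilde O(n^{1-\delta})$ space and outputs a $(1+\eps)$-approximation of $M^*$ with probability $1-o(1)$, where
\begin{enumerate}
\item $\delta=(\eps/c)^{O(1/\eps)}$ in general, and
\item $\delta=\poly(\eps)$ if $G$ excludes a fixed minor.
\end{enumerate}
\end{theorem}

Together with~\cite{AN21}, these theorems show that the best saving $\delta$ is $\eps^{\Theta(1)}$ for planar graphs and $\exp(-\eps^{-\Theta(1)})$ for each arboricity $c\ge2$. The constant-factor algorithms above use nothing about planar graphs beyond their arboricity. For accurate estimates, the two classes are exponentially far apart. We do not determine the exact power of $1/\eps$: our bounds place it between $1/4$ and $1$.

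Both theorems turn on how well $M^*$ is characterized by the numbers of copies of subgraphs with at most $r$ edges. Sampling vertices estimates these numbers in $n^{1-\Omega(1/r)}$ space. For Theorem~\ref{thm:upper}, we combine known tools to reduce the degree and to express $M^*$ approximately in terms of such counts.

Theorem~\ref{thm:lower} has two parts. The first is a pair of graphs with equal counts up to $r=2^{\Omega(\ell)}$, whose matching sizes differ by $\Omega(n/\ell^4)$. We join two networks of depth $\ell$ at their top layers. Each top node is reached by some number $k\le 2^\ell$ of paths from unmatched vertices, and an augmenting path can cross from one side to the other only where both numbers are positive. We wire the networks so that a small subgraph sees only a polynomial of degree at most $r$ in $k$. A few nodes with very large $k$ then hide the difference between $k=0$ and $k=1$.

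The second part shows that an algorithm with few passes learns nothing beyond these counts. We hide one copy of a fixed graph among random edges, and expand the acceptance probability as a sum over its subgraphs. Every large subgraph contributes $O(n^{-2})$, which is small enough to let us replace $\Theta(n)$ copies one at a time. Table~\ref{tab} compares our results with earlier ones.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||l|l|l|l|l|}
\hline
Reference & Graph class & Stream & Passes & Factor & Space\\
\hline
\cite{CJMM17} & Arboricity $\le c$ & Insert-Only & 1 & $22.5c+6$ & $\polylog n$\\
\cite{MV18} & Arboricity $\le c$ & Insert-Only & 1 & $c+2$ & $\polylog n$\\
\cite{McG26} & Arboricity $\le c$ & Insert/Delete & 1 & $c+2$ & $\tilde O(n^{2/3})$\\
\cite{AN21} & Planar & Insert-Only & $p$ & $1+\eps$ & $\ge n^{1-O(\eps p)}$\\
\hline
This paper & Minor-free & Insert/Delete & 1 & $1+\eps$ & $n^{1-\poly(\eps)}$\\
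This paper & Arboricity $\le c$ & Insert/Delete & 1 & $1+\eps$ & $n^{1-(\eps/c)^{O(1/\eps)}}$\\
This paper & Degree $\le3$ & Insert-Only & $\gamma\eps^{-1/4}$ & $1+\eps$ & $\ge n^{1-\exp(-\Omega(\eps^{-1/4}))}$\\
\hline
\end{tabular}
\caption{Estimating $M^*$ in adversarial order, for fixed $c$ and $\eps$. The factors in the first three rows are to be multiplied by $1+\eps$.}
\label{tab}
\end{table}

\subsection{Further Related Streaming Work}

Assadi, Khanna and Li~\cite{AKL17} studied matching size estimation in general graphs. For finding a matching in one pass and $\tilde O(n)$ space, Assadi, Jiang and Xiang~\cite{AJX26} proved that the greedy factor $2$ is optimal. Random order is much easier. There, one can estimate $M^*$ within a constant factor in polylogarithmic space for all graphs~\cite{FHM26}, and within $\eps n$ in logarithmic space for bounded degree~\cite{MMPS17}.

Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20} used graphs with equal local statistics and different matching sizes to prove lower bounds for edge sampling. Their degrees grow with the order of the statistics, whereas ours stay at $3$. Behnezhad, Roghani and Rubinstein~\cite{BRR23} proved a $\Delta^{\Omega(1/\eps)}$ query lower bound for local computation of matchings in graphs of large degree $\Delta$. That bound does not address algorithms that read the whole graph and have nearly linear memory.

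Fei, Minzer and Wang~\cite{FMW26} proved near-linear space lower bounds for constraint satisfaction problems with $o(\log n)$ passes. Their instances cannot be distinguished from neighborhoods of any constant radius. Matching size in bounded degree graphs can be approximated from such neighborhoods, so we need a quantitative statement about subgraph counts. Like theirs, our proof splits a protocol into fixed and pseudorandom parts, a method from lifting theorems~\cite{GPW17}. The hybrid argument over copies follows~\cite{AN21}.

\section{Preliminaries and Notations}

Graphs are simple, and $M^*(G)$ is the size of a maximum matching of $G$. A $(1+\eps)$-approximation is a number between $M^*$ and $(1+\eps)M^*$. The endpoints of a maximum matching cover all edges, so a graph of maximum degree $\Delta$ has at most $2\Delta M^*$ edges. The notation $\tilde O(\cdot)$ hides polylogarithmic factors in $n$ and constants depending on $c$ and $\eps$. We write $(k)_j=k(k-1)\cdots(k-j+1)$.

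We identify a set of edges with the graph that it forms. Let $\sub(F,G)$ be the number of edge sets of $G$ that are isomorphic to $F$. A {\em colored graph} has its edges colored by $\{1,2,3\}$ so that each color class is a matching. Isomorphisms of colored graphs must preserve colors.

\begin{definition}
Two colored graphs $B_0,B_1$ are {\em $r$-equivalent} if they have the same number of vertices and $\sub(F,B_0)=\sub(F,B_1)$ for every connected colored graph $F$ with at most $r$ edges.
\end{definition}

The equality then holds for disconnected $F$ with at most $r$ edges as well. Indeed, let $F_1$ be a component of $F$ and let $F_2$ be the rest. The product $\sub(F_1,B)\sub(F_2,B)$ is a positive multiple of $\sub(F,B)$ plus a fixed combination of counts of graphs with fewer components and no more edges. By induction, $\sub(F,B)$ is a polynomial in the connected counts.

\section{Algorithms for Bounded Arboricity Graphs}

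In this section we assume that $1/\eps$ is an integer and $\eps\le1/10$.

\subsection{Characterization lemmas}

\begin{lemma}[Solomon~\cite{Sol18}]\label{lem:sparsifier}
Let $G$ have arboricity at most $c$, and let $\Delta=10c(5/\eps+1)$. Let each vertex $v$ select any $\min\{\Delta,\deg(v)\}$ of its edges, and let $H$ consist of the edges selected by both endpoints. Then $M^*(G)\le(1+\eps)M^*(H)$.
\end{lemma}

If each vertex selects its last $\Delta$ edges in the stream, then $H$ is exactly the set of $(\Delta-1)$-good edges of~\cite{CJMM17}. That paper counts the edges of $H$. We count its small connected subgraphs, using the standard link between subgraph counts and the roots of the matching polynomial~\cite{ACFK16,PR17}.

\begin{lemma}\label{lem:counts}
For $\Delta\ge2$ there are $r=\Delta^{O(1/\eps)}$ and real numbers $\beta_F$, indexed by the connected graphs with at most $r$ edges, such that every graph $H$ of maximum degree at most $\Delta$ satisfies
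\begin{equation}\label{eq:counts}
\Big|\sum_F\beta_F\sub(F,H)-M^*(H)\Big|\le2\eps M^*(H).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z(x)=\sum_M x^{|M|}$, summed over all matchings of $H$. By the theorem of Heilmann and Lieb~\cite{HL72},
\[
Z(x)=\prod_{i=1}^{M^*}(1+\theta_ix)\qquad\text{with }0<\theta_i\le4\Delta .
\]
A matching is determined by the edge, if any, that it uses at each vertex of a vertex cover. So there are at most $(\Delta+1)^{2M^*}$ matchings. For $\lambda=(\Delta+1)^{2/\eps}$ this gives $\lambda^{M^*}\le Z(\lambda)\le\lambda^{(1+\eps)M^*}$, that is,
\[
M^*\le\sum_i\log_\lambda(1+\lambda\theta_i)\le(1+\eps)M^* .
\]
Put $b=1+4\Delta\lambda$. For $\theta\in[0,4\Delta]$ we have $1+\lambda\theta=b(1-y)$, where $y\in[0,1-1/b]$ is affine in $\theta$. Truncating the series of $\ln(1-y)$ after $r=\lceil b\ln(2b/\eps)\rceil$ terms causes an error of at most $be^{-r/b}\le\eps/2$. After subtracting the value at $\theta=0$ and dividing by $\ln\lambda$, we have a polynomial $g$ of degree at most $r$ with $g(0)=0$ and $|g(\theta)-\log_\lambda(1+\lambda\theta)|\le\eps$. Hence $\sum_ig(\theta_i)$ is within $2\eps M^*$ of $M^*$.

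It remains to express $\sum_i\theta_i^j$, for $1\le j\le r$, by subgraph counts. This sum is a fixed multiple of the coefficient of $x^j$ in $\ln Z(x)$. Give each edge its own variable. The coefficient of a monomial in $\ln Z$ depends only on the subgraph formed by its variables, as we see by setting the others to zero. It vanishes if that subgraph is disconnected, because $Z$ then factorizes. So $\sum_i\theta_i^j$ is a fixed linear combination of counts of connected graphs with at most $j$ edges.
\end{proof}

\begin{lemma}\label{lem:minor}
Fix $h$. If \eqref{eq:counts} is required only for graphs with no $K_h$ minor, then $r=\poly(\Delta/\eps)$ suffices.
\end{lemma}

\begin{proof}
Kumar, Seshadhri and Stolman~\cite{KSS21} showed that $Q=\poly(\Delta/\eta)$ adjacency list queries estimate the matching size of such an $n$-vertex graph within $\eta n$, with probability $2/3$. Take $\eta=\eps/(10\Delta)$ and $r=Q\Delta$. Map each graph $H$ in the class, with $m\ge1$ edges, to the point $(x,z)$ with $x_F=\sub(F,H)/m$ and $z=M^*(H)/m$. The class is closed under disjoint unions, so the closure $C$ of these points is compact and convex.

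We claim that $(x,z),(x,z')\in C$ implies $|z-z'|\le4\eta$. Take graphs approaching the two points. By taking disjoint copies and adjusting isolated vertices, we may assume that both have $m$ edges and $2m$ vertices, with $m\to\infty$. Randomly permute the vertex names and the adjacency lists. Fix the coins of the query algorithm, and let each query reveal a whole list.

A run reveals a labeled graph $U$, say with $v$ vertices and $j$ components. Its probability is the number of embeddings of $U$ that use all edges at the queried vertices, times a factor $O(m^{-v})$ that is the same for both inputs. By inclusion--exclusion over further edges at those vertices, this number is $m^j(g_U(x)+o(1))$ for a polynomial $g_U$. There are finitely many isomorphism types of $U$. Each arises in $O(m^{v-j})$ runs, since the algorithm chooses the first name in each component. The runs on the two inputs therefore have statistical distance $o(1)$. Some output is then within $2\eta m$ of both matching sizes, which proves the claim.

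Thus $C$ and $C+(0,5\eta)$ are disjoint, and a linear functional strictly separates them. Its coefficient on $z$ is nonzero, so we may take it to be $1$. The functional then varies by less than $5\eta$ on $C$. Hence $z$ is within $5\eta$ of an affine function of $x$. The constant term can be absorbed, because $x_F=1$ when $F$ is a single edge. The error in \eqref{eq:counts} is at most $5\eta m\le\eps M^*(H)$.
\end{proof}

\subsection{$\tilde O(n^{1-\delta})$ space algorithm for insertion/deletion streams}

Algorithm~\ref{alg} estimates the counts by sampling vertices, as in~\cite{HP16}. It uses two known sketches.
\begin{itemize}
\item For a given vertex $v$, one can recover $\min\{\Delta,\deg(v)\}$ of its edges with probability $1-n^{-2}$ in $\tilde O(\Delta)$ space. Keep $\Delta$ independent linear $L_0$ samplers~\cite{JST11}, and subtract each recovered edge from the later ones.
\item In $\tilde O(\kappa^2)$ space, one can compute a number that with high probability equals $M^*$ whenever $M^*\le\kappa$~\cite{CCEHMMV16}.
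\end{itemize}

\begin{algorithm}[ht]
{\bf Initialization:} Take $\Delta$ from Lemma~\ref{lem:sparsifier}, and $r$ and $\beta_F$ from Lemma~\ref{lem:counts} or~\ref{lem:minor}. Let $\kappa=n^{1/3}$. Put each vertex in $S$ independently with probability $q=n^{-1/(4r+4)}$.

\medskip
{\bf Stream Processing:} Maintain the first sketch for every $v\in S$, and the second sketch for $G$.

\medskip
{\bf Post Processing:} Let $H_S$ consist of the edges recovered at both endpoints. Let $Y$ be the sum of $\beta_F\,q^{-|V(F)|}$ over the connected edge sets $F$ of $H_S$ with at most $r$ edges. If $Y>\kappa/2$, return $Y$. Otherwise return the answer of the second sketch.
\caption{Estimating $M^*$ from subgraph counts}
\label{alg}
\end{algorithm}

\begin{proofof}{Theorem~\ref{thm:upper}}
For the analysis, imagine that every vertex runs the first sketch. With probability $1-o(1)$ this defines a graph $H$ as in Lemma~\ref{lem:sparsifier}. It is independent of $S$, and $H_S=H[S]$. Condition on $H$ and write $M^*=M^*(G)$. By Lemma~\ref{lem:sparsifier} and \eqref{eq:counts}, $|\E Y-M^*|\le3\eps M^*$.

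The graph $H$ has $O(M^*)$ connected edge sets of size at most $r$, and each shares a vertex with $O(1)$ others. So the variance of $Y$ is $O(M^*q^{-r-1})=O(M^*n^{1/4})$. By Chebyshev's inequality, $|Y-\E Y|\le\eps\max\{M^*,\kappa\}$ with probability $1-o(1)$.

If $M^*>\kappa$, then $Y=(1\pm4\eps)M^*>\kappa/2$, and we return $Y$. If $M^*\le\kappa$ and $Y\le\kappa/2$, we return the exact answer. If $M^*\le\kappa$ and $Y>\kappa/2$, then $M^*\ge\kappa/4$, so $Y=(1\pm7\eps)M^*$. Rescaling $\eps$ and the output gives a $(1+\eps)$-approximation.

We abort in the unlikely event that $|S|>2qn$. The space is $\tilde O(qn+\kappa^2)=\tilde O(n^{1-1/(4r+4)})$. Lemma~\ref{lem:counts} gives the first value of $\delta$. Lemma~\ref{lem:minor} gives the second, since $H$ excludes every minor that $G$ excludes.
\end{proofof}

\section{Lower Bounds for Bounded Arboricity Graphs}

\subsection{Graphs with equal subgraph counts}

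We first show that the order $r$ in Lemma~\ref{lem:counts} must be exponentially large.

\begin{lemma}\label{lem:pair}
For every sufficiently large $\ell$ and $r=\lfloor2^{\ell/3}\rfloor$, there are $r$-equivalent colored graphs $B_0,B_1$, on some number $K$ of vertices, such that $M^*(B_1)-M^*(B_0)\ge K/(3000\,\ell^4)$.
\end{lemma}

Let $a=1/(16\ell^2)$. Draw $\xi\in[0,1]$ with density $a\xi^{a-1}$, and toss independent coins of bias $\xi$. Let $\nu_i$ be the distribution of the number of heads in $2^i$ tosses, and write $\nu=\nu_\ell$. The beta integral gives
\begin{equation}\label{eq:nu}
\nu_i(0)=\prod_{j=1}^{2^i}\frac{j}{j+a},\qquad
\nu_i(k)=\nu_i(0)\,\frac{a(a+1)\cdots(a+k-1)}{k!}\quad(1\le k\le2^i).
\end{equation}
In particular, $\nu(0)\ge1-a\ell\ge1/2$, and $\nu(k)\ge a/(2k)$ for $1\le k\le 2^\ell$.

Let $k_1,k_2$ be the numbers of heads in two blocks of $L=2^i$ tosses with the same $\xi$. Given $k_1+k_2$, the positions of the heads are uniform. Given $k_1$, the variable $\xi$ has a beta distribution. Hence
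\begin{equation}\label{eq:moments}
\E[(k_1)_u(k_2)_v\mid k_1+k_2=k]=C_{L,u,v}\,(k)_{u+v},\qquad
\E[(k_2)_v\mid k_1=k]=(L)_v\prod_{j=0}^{v-1}\frac{k+a+j}{L+1+a+j},
\end{equation}
where $C_{L,u,v}$ does not depend on $k$. So under either conditioning, a polynomial of total degree $d$ in $(k_1,k_2)$ has as its expectation a polynomial of degree at most $d$ in $k$. This is a classical property of conjugate priors~\cite{DKS08}. By \eqref{eq:nu}, we also have
\begin{equation}\label{eq:half}
\Pr[k_2=0\mid k_1=1]=\frac{\nu_{i+1}(1)}{2\nu_i(1)}\le\frac12 .
\end{equation}

The next lemma uses the heavy tail of $\nu$ to hide mass placed at $k=1$. Moment matching of this kind is familiar from support size estimation~\cite{RRSS09}, and the use of squares follows \v Spalek~\cite{Spa08}.

\begin{lemma}\label{lem:witness}
There is a function $w:\{0,\dots,2^\ell\}\to\mathbb Q$ with $w(1)=1$ and $|w(k)|\le2\nu(k)$ for $k\ne1$, such that $\sum_kw(k)g(k)=0$ for every polynomial $g$ of degree at most $r$.
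\end{lemma}

\begin{proof}
Let $u$ be one of the first $4/a$ primes, and let $x_j=uj^2$ for $0\le j\le r$. Since $u\le\poly(\ell)$, these points are at most $2^\ell$. Lagrange interpolation gives $g(1)=\sum_j\Lambda_jg(x_j)$. Here $\Lambda_0=\prod_{i\ge1}(1-1/x_i)\in(0,1)$, and for $j\ge1$,
\[
|\Lambda_j|\le\frac1{x_j}\prod_{\substack{1\le i\le r\\ i\ne j}}\frac{i^2}{|j^2-i^2|}
=\frac{2}{x_j}\cdot\frac{(r!)^2}{(r+j)!\,(r-j)!}\le\frac2{x_j}.
\]
Put weight $1$ at the point $1$ and weight $-\Lambda_j$ at $x_j$, and let $w$ be the average of these weights over the $4/a$ primes. Different primes share no nonzero point $x_j$. So $|w(k)|\le a/(2k)\le\nu(k)$ for $k\ge2$, and $|w(0)|\le1\le2\nu(0)$.
\end{proof}

For $b\in\{0,1\}$, define
\[
\pi_b(k,k')=\nu(k)\nu(k')+b\cdot\frac{\nu(1)}2\,w(k)w(k').
\]
Lemma~\ref{lem:witness} and $\nu(1)\le a$ show that $\pi_b\ge0$. Both marginals of $\pi_b$ equal $\nu$, since $\sum_kw(k)=0$. Moreover, $\pi_1(1,1)\ge a/4$.

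\paragraph{The network.}
Let $m$ be a large common multiple of the denominators of all these probabilities. The network has a left side and a right side. Each side has levels $0,\dots,\ell$, with $m$ nodes per level. Every node has a {\em count}, and the counts at level $i$ occur in exactly the proportions $\nu_i$. The level-$0$ nodes of count $1$ are {\em marked}.

Each node at level $i+1$ carries a pair $(k_1,k_2)$, and its count is $k_1+k_2$. The pairs occur in exactly the proportions of two blocks of $2^i$ tosses with the same $\xi$. For each color $j\in\{1,2\}$ and each $k$, link the level-$(i+1)$ nodes with $k_j=k$ to the level-$i$ nodes of count $k$ on the same side, by a uniformly random bijection. The count of a node is then the number of downward paths from it to marked nodes.

Join the two top levels by a perfect matching, whose edges we call {\em bridges}. Choose it uniformly among those with exactly $\pi_b(k,k')m$ bridges between counts $k$ and $k'$. Finally, keep each bridge independently with probability $1/(2\ell)$.

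\paragraph{The graph.}
Replace each node $v$ by vertices $v^-,v^+$ joined by an edge of color $3$. A link from $u$ up to $v$ becomes an edge $u^+v^-$ of the same color. A kept bridge $uv$ becomes an edge $u^+v^+$ of color $1$. For each marked node $v$, attach a new leaf to $v^-$ by an edge of color $1$. There are $O(1)$ parallel edges in expectation, and we delete them; this does not affect any limit below. Call the resulting random colored graph $G_b$. Its number of vertices is the same for all outcomes and both values of $b$, and is at most $5\ell m$.

The edges of color $3$ match every vertex except the new leaves. An augmenting path climbs from a marked node to the top of one side, crosses a bridge, and descends to a marked node on the other side. Therefore
\begin{equation}\label{eq:paths}
M^*(G_b)=2(\ell+1)m+(\text{the maximum number of disjoint such paths}).
\end{equation}

\paragraph{The limit tree.}
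Exploring a bounded neighborhood in the network takes boundedly many samples without replacement. So as $m\to\infty$, the network with all bridges present converges locally to an infinite tree $T_b$ with random counts. The shape of this tree does not depend on $b$. At a node, the {\em downward branch} consists of its two lower neighbors and everything beyond them; at level $0$ it consists of the node itself. There is also one {\em upward branch} for each upper link or bridge. Given the count of the node, its branches are independent.

\begin{lemma}\label{lem:marks}
For every set $U$ of at most $r$ level-$0$ nodes of the tree, the probability that all of $U$ is marked is the same in $T_0$ and $T_1$.
\end{lemma}

\begin{proof}
Consider $T_0$, and a branch at a node of count $k$ that contains $d$ nodes of $U$. We claim that the conditional probability that these are all marked is a polynomial in $k$ of degree at most $d$. This is trivial for $d=0$. Otherwise, use induction on the distance to the farthest of them.
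\begin{itemize}
\item For a downward branch at level $0$, the probability is $k$.
\item For another downward branch, it is $\E[g_1(k_1)g_2(k_2)\mid k_1+k_2=k]$. Here $g_j$ is the product of the polynomials of the remaining branches at the $j$-th lower neighbor.
\item For an upward branch along a link, it is $\E[g_1(k_1+k_2)g_2(k_2)\mid k_1=k]$. Here $g_1$ accounts for the upward branches at the upper node, and $g_2$ for the remaining branches at that node's other lower neighbor.
\item For a branch along a bridge it is constant, since $\pi_0$ is a product distribution.
\end{itemize}
In the two middle cases $\deg g_1+\deg g_2\le d$, so \eqref{eq:moments} proves the claim.

Now restrict to a finite subtree containing $U$. The law of its counts in $T_1$ has density
\[
\prod_{\text{bridges}}\Big(1+\frac{\nu(1)}2\cdot\frac{w(k)}{\nu(k)}\cdot\frac{w(k')}{\nu(k')}\Big)
\]
with respect to the law in $T_0$, where $k,k'$ are the counts at the ends of the bridge. Expand the product, and consider the term of a nonempty set $D$ of bridges. Cutting the bridges in $D$ splits the subtree into pieces that are independent in $T_0$. The pieces form a tree, so one of them meets exactly one bridge of $D$. By the claim, this piece contributes a factor $\sum_kw(k)g(k)$ with $\deg g\le r$, which is zero. Only the term $D=\emptyset$ remains.
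\end{proof}

\begin{proofof}{Lemma~\ref{lem:pair}}
Fix $\ell$ and let $m\to\infty$. Let $F$ be a connected colored graph with at most $r$ edges. If $F$ has a cycle, then $\E\sub(F,G_b)=o(m)$. If $F$ is a tree, then $\E\sub(F,G_b)/m$ converges to a finite sum over placements of $F$ in the limit. Each term is the probability that certain bridges are kept and that at most $r$ given nodes are marked. By Lemma~\ref{lem:marks},
\begin{equation}\label{eq:close}
\E\sub(F,G_1)-\E\sub(F,G_0)=o(m).
\end{equation}

Next we compare the matching sizes. Every path in \eqref{eq:paths} uses a kept bridge with two positive counts. In $G_0$, the expected number of these is at most $m(a\ell)^2/(2\ell)=ma/(32\ell)$.

In $G_1$, call a bridge {\em thin} if it is kept and both its counts are $1$. The expected number of thin bridges is at least $ma/(8\ell)$. Each lies on a unique path, all of whose nodes have count $1$. Two such paths can intersect only if they end at a common marked node. Fix a thin bridge in the limit tree. On each side, its path has $\ell$ nodes below the top, and each of them has one other upward branch. By \eqref{eq:half}, each upper neighbor of a node of count $1$ has count $1$ with probability at most $1/2$. So climbing within one such branch reaches, in expectation, at most $1/2$ top nodes of count $1$. Each of these keeps its bridge with probability $1/(2\ell)$. The expected number of conflicting thin bridges is thus at most $2\ell\cdot\frac12\cdot\frac1{2\ell}=\frac12$. The thin bridges with no conflict give at least $ma/(16\ell)-o(m)$ disjoint paths in expectation. Hence
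\[
\E M^*(G_1)-\E M^*(G_0)\ge\frac{ma}{32\ell}-o(m)=\frac{m}{512\ell^3}-o(m).
\]

Let $B_b'$ be a disjoint union of all outcomes of $G_b$, with multiplicities proportional to their probabilities, chosen so that $B_0'$ and $B_1'$ have the same number $K'$ of vertices. Their matching sizes differ by at least $K'/(2560\ell^4)-o(K')$. By \eqref{eq:close}, their connected counts differ by $o(K')$.

It remains to make the counts equal. For a colored graph $B$, let $v(B)$ be the integer vector that lists $|V(B)|$ and the counts of all connected colored graphs with at most $r$ edges. It is additive under disjoint unions. The lattice generated by all these vectors has a finite basis that depends only on $r$, and each basis vector has the form $v(B)-v(B')$. The coordinates of $v(B_1')-v(B_0')$ in this basis are integers of size $o(K')$. So adding $o(K')$ vertices to each side, in new components, makes the vectors equal. This changes the matching sizes by $o(K')$, and a large enough $m$ proves the lemma.
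\end{proofof}

\subsection{Protocols see only small subgraphs}\label{sec:protocol}

Fix $K$, an integer $R\ge3$, and $0<\delta\le1/2$. In this subsection, $O(\cdot)$ hides constants depending on these three numbers. Let $\Omega$ be the set of pairs of vertices in $[n]$, and put
\[
s=\lceil n^{1-\delta}\rceil,\qquad N=\lceil n^{1-\delta/2}\rceil,\qquad\rho=s/N=O(n^{-\delta/2}).
\]
There is one player for each color. Player $i$ holds a list $X_i\in\Omega^N$, whose positions we call {\em slots}. In a fixed order, the players write $R$ messages of $s$ bits on a blackboard. The protocol is deterministic, and the messages determine whether it accepts.

Fix $W\subseteq[n]$ with $|W|\ge n/2$. To {\em plant} a colored graph $F$ with at most $K$ vertices, choose a uniformly random injection $\phi:V(F)\to W$. Give the edges $e$ of color $i$ distinct uniformly random slots $\sigma(e)$ of player $i$, and put $\phi(e)$ in slot $\sigma(e)$. All other slots are independent and uniform in $\Omega$. Let $\acc(F)$ be the probability that the protocol accepts.

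\begin{lemma}\label{lem:plant}
If $B_0,B_1$ are $r$-equivalent colored graphs on $K$ vertices and $r\ge40\cdot2^R/\delta$, then $|\acc(B_0)-\acc(B_1)|=O(n^{-2})$.
\end{lemma}

We begin by refining the protocol. A {\em cell} is a nonempty set $A\subseteq\Omega^N$, together with a set of {\em fixed} slots on which its members agree. The other slots are {\em free}. Let $\mu(A)$ be the fraction of assignments to the free slots that lie in $A$. On these assignments, the uniform distribution on $A$ has density $f_A=\mathbf 1_A/\mu(A)$. The cell is {\em flat} if the marginal of $f_A$ on every set of at most $K$ free slots is at most $2$ everywhere.

Each player starts with the flat cell $\Omega^N$. When a player speaks, we partition its current cell $A$ as follows. While at least a $2^{-s}$ fraction of $A$ is unassigned, take the unassigned lists that send the most common message. As long as this set is not flat, fix at most $K$ more slots to values at which the marginal exceeds $2$, and discard the lists that disagree. Each such step at least doubles $\mu$. Declare the result a new cell, and repeat with the lists still unassigned. The player announces the cell that contains its list, or {\em aborts} if there is none. The announcement determines the original message.

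Choosing a message reduces $\mu$ by a factor of at most $2^{2s}$, and always $\mu\le1$. So a player takes at most $2sR$ fixing steps in total. Every cell that occurs is therefore flat, has $O(s)$ fixed slots, and satisfies $f_A\le2^{2sR}$. If the lists are uniform, the abort probability is at most $R2^{-s}$, and given the announcements so far the lists are independent and uniform on their cells.

From now on, let the lists be uniform and independent of $\phi$ and $\sigma$. Let $I_e$ indicate that slot $\sigma(e)$ holds $\phi(e)$. For $P\subseteq F$, let $\mathcal E_P$ be the event that there is no abort and that, for each $e\in P$, slot $\sigma(e)$ ends up fixed and $I_e=1$. The next lemma is where the limit on the number of messages matters.

\begin{lemma}\label{lem:fixed}
$|\Omega|^{|P|}\Pr[\mathcal E_P]=O\big(\rho^{|V(P)|/2^R}\big)$.
\end{lemma}

\begin{proof}
For each edge of $P$, specify the message in which its slot becomes fixed. There are $O(1)$ choices. The edges of one message have one color, so they form a matching. Call an edge {\em fresh} if it shares no vertex with an edge of an earlier message. In each message, the edges that are not fresh at most double the number of vertices reached, and each fresh edge adds two. So there are at least $|V(P)|/2^R$ fresh edges.

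Go through the messages in order, conditioning on the earlier announcements and on $\phi,\sigma$ for the earlier edges. First reveal $\phi$ and $\sigma$ for the $j$ edges of this message that are not fresh. By flatness, their slots are free and hold the required values with probability at most $2|\Omega|^{-j}$. Next reveal the new cell, and then $\phi$ and $\sigma$ for the fresh edges, one at a time. The slot of a fresh edge is newly fixed with probability $O(\rho)$. Its endpoints are uniform among at least $n/2-K$ unused vertices, so it equals the value of that slot with probability $O(1/|\Omega|)$. Multiplying these bounds proves the lemma.
\end{proof}

For the free slots we need a version of the standard level-$t$ inequality that does not depend on the alphabet size. For a function $h$ on a product $\Omega^I$ with the uniform measure, and $J\subseteq I$, let
\[
h^{=J}(y)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,\E[h(X)\mid X_{J'}=y_{J'}].
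\]
This is the orthogonal projection of $h$ onto the functions of $X_J$ that have mean zero in each coordinate of $J$.

\begin{lemma}\label{lem:level}
If $0\le h\le2^d$ with $d\ge2$, and $\E h\le2$, then $\sum_{|J|=t}\|h^{=J}\|_1^2\le16(4d)^t$.
\end{lemma}

\begin{proof}
Martingale differences $Y_j$ satisfy $\|\sum_jY_j\|_d^2\le(d-1)\sum_j\|Y_j\|_d^2$, by an inequality of Rio~\cite{Rio09}. Suppose that each $\psi_J$, for $|J|=t$, depends only on $X_J$ and has mean zero in each coordinate of $J$. Then
\[
\Big\|\sum_J\psi_J\Big\|_d^2\le d^t\sum_J\|\psi_J\|_\infty^2 .
\]
To see this, group the terms by $j=\max J$. The groups are martingale differences. Within the $j$-th group, condition on $X_j$ and use induction on $t$.

Let $a_J=\|h^{=J}\|_1$ and $\psi_J=a_J\,(\operatorname{sign}h^{=J})^{=J}$. Then $\E[h\psi_J]=a_J^2$ and $\|\psi_J\|_\infty\le2^ta_J$. Also $\|h\|_{d/(d-1)}\le\|h\|_1^{1-1/d}\|h\|_\infty^{1/d}\le4$. H\"older's inequality gives $\sum_Ja_J^2\le4\,(4d)^{t/2}(\sum_Ja_J^2)^{1/2}$, as required.
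\end{proof}

\begin{proofof}{Lemma~\ref{lem:plant}}
Define $\Gamma(F)=\sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\acc(F')$, which depends only on the isomorphism type of $F$. Then $\acc(B)=\sum_{F\subseteq E(B)}\Gamma(F)$. The terms with at most $r$ edges have the same sum for $B_0$ and $B_1$. There are $O(1)$ other terms, so it suffices to prove $\Gamma(F)=O(n^{-2})$ when $|F|>r$.

Given $\phi$ and $\sigma$, planting $F'$ has density $\prod_{e\in F'}|\Omega|I_e$ with respect to uniform lists. Hence
\[
\Gamma(F)=\E\Big[\mathbf 1(\text{accept})\prod_{e\in F}(|\Omega|I_e-1)\Big].
\]
Aborts contribute at most $R2^{-s}|\Omega|^{|F|}=O(n^{-2})$. Otherwise, condition on $\phi$, $\sigma$ and all announcements, and let $f_i$ be the density of the last cell of player $i$. The edges with fixed slots have known factors, each at most $|\Omega|I_e+1$ in absolute value. If $S_i$ is the set of edges of color $i$ with free slots, the product of their factors has expectation $f_i^{=\sigma(S_i)}(\phi(S_i))$. So it suffices to bound, for each partition $F=P\cup D\cup S$, the quantity
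\begin{equation}\label{eq:term}
\E\Big[\,|\Omega|^{|P|}\,\mathbf 1(\mathcal E_P)\,\mathbf 1(\sigma(D)\text{ fixed},\ \sigma(S)\text{ free})\prod_{i=1}^3\big|f_i^{=\sigma(S_i)}(\phi(S_i))\big|\Big].
\end{equation}
By flatness, each of the last three factors is $O(1)$. Let $t=\lceil8/\delta\rceil$, so that $\rho^{t/2}=O(n^{-2})$.

If $|V(P)|\ge t2^R$, then \eqref{eq:term} is $O(\rho^t)$ by Lemma~\ref{lem:fixed}. Otherwise, fewer than $3t2^R$ edges of $F$ touch $V(P)$. Since $r\ge3t2^R+6t$, there is a set $Z$ of $t$ edges that avoid $V(P)$, have the same color $i$, and lie all in $D$ or all in $S$. Condition on the announcements, on $\sigma$ outside $Z$, and on $\phi$ outside $V(Z)$. This determines $\mathcal E_P$. We show that the remaining factors in \eqref{eq:term} have conditional expectation $O(\rho^{t/2})$. This is enough, because $|\Omega|^{|P|}\Pr[\mathcal E_P]=O(1)$.

If $Z\subseteq D$, then its slots are all fixed with probability $O(\rho^t)$.

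Suppose $Z\subseteq S$. The edges of $S_i\setminus Z$ share no vertex with $Z$, so their slots and values are determined, and we may assume that these slots are free. Expanding the definition of the projection in these slots writes $f_i^{=\sigma(S_i)}(\phi(S_i))$ as a signed sum of $O(1)$ terms $h^{=\sigma(Z)}(\phi(Z))$. Each $h$ is obtained from $f_i$ by setting some of these slots to their values and averaging over the others. So $0\le h\le2^{2sR}$, and $\E h\le2$ by flatness. The pair $(\sigma(Z),\phi(Z))$ takes each value with probability $O(N^{-t}|\Omega|^{-t})$. By Cauchy--Schwarz and Lemma~\ref{lem:level}, the contribution of each $h$ is at most
\[
O(N^{-t})\sum_{|J|=t}\|h^{=J}\|_1=O(N^{-t}\cdot N^{t/2}\cdot s^{t/2})=O(\rho^{t/2}).
\]
\end{proofof}

\subsection{The $n^{1-\delta}$ space lower bound for insert-only streams}

\begin{proofof}{Theorem~\ref{thm:lower}}
Let $\ell=\lfloor(6000\eps)^{-1/4}\rfloor$, and take $B_0,B_1,K,r$ from Lemma~\ref{lem:pair}. Suppose that an algorithm uses $p\le\ell/18$ passes and at most $n^{1-\delta}$ bits, where $\delta=2^{-\ell/7}$. Put $R=3p$. For small $\eps$ we have
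\[
40\cdot2^R/\delta\le40\cdot2^{13\ell/42}\le r .
\]
Take $s$ and $N$ as in Section~\ref{sec:protocol}. The graphs $B_0$ and $B_1$ have the same number $m_i$ of edges of color $i$.

Let $T=\lfloor n/(2K)\rfloor$. For $0\le j\le T$, define a random stream $\mathcal D_j$ as follows. Place $T$ vertex-disjoint graphs uniformly at random in $[n]$, of which the first $j$ are copies of $B_1$ and the rest are copies of $B_0$. Give player $i$ all their edges of color $i$, together with $N-m_i$ independent uniform pairs, which we call decoys. Each player discards every edge that shares a vertex with another edge it holds. The stream consists of the remaining edges of players $1$, $2$ and $3$ in turn, each in sorted order.

Each player contributes a matching. The probability that two players hold the same pair is $O(N/n)=o(1)$. Outside this event, the stream is a simple graph of maximum degree at most $3$. (On other streams we stop the algorithm if it exceeds its space.) Each decoy adds at most one edge and removes at most two edges of the copies. So the matching size is $T\cdot M^*(B_0)\pm O(N)$ under $\mathcal D_0$ and $T\cdot M^*(B_1)\pm O(N)$ under $\mathcal D_T$. These values differ by at least $n/(6000\ell^4)-o(n)\ge\eps n-o(n)$. A $(1+\eps)$-approximation exceeds $M^*$ by at most $\eps n/2$. Comparing the output with a threshold therefore distinguishes $\mathcal D_0$ from $\mathcal D_T$ with advantage $1/3-o(1)$.

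Now compare $\mathcal D_{j-1}$ with $\mathcal D_j$. Fix the coins of the algorithm and the positions of all copies except the $j$-th. Let $W$ be the set of vertices outside the fixed copies, so that $|W|\ge n/2$. Let $X_i$ list, in random order, the decoys of player $i$ and its edges from the $j$-th copy. These lists are distributed exactly as when $B_0$ is planted, under $\mathcal D_{j-1}$, or when $B_1$ is planted, under $\mathcal D_j$. Each player can compute its part of the stream from its list. The players can thus run the algorithm with $R$ messages of $s$ bits, the last of which gives the result of the comparison. By Lemma~\ref{lem:plant}, the advantage between $\mathcal D_{j-1}$ and $\mathcal D_j$ is $O(n^{-2})$.

Summing over $j$ bounds the advantage between $\mathcal D_0$ and $\mathcal D_T$ by $O(1/n)$, a contradiction for large $n$. Since $\ell=\Theta(\eps^{-1/4})$, the theorem follows.
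\end{proofof}

\end{document}
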